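\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\F}{\mathcal F}
\newcommand{\vac}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Vertex Lie algebras and universal energy bounds]
{Vertex Lie algebras, reflection positivity and universal energy bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{Primary 17B69; Secondary 81T40, 81T05}

\begin{abstract}
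The vertex operators of a unitary M\"obius vertex algebra are shown to
satisfy polynomial energy bounds on every unitary module, with constants
that depend on the conformal weight alone. Consequences for structure
constants and for the levels of vertex Lie algebras are derived.
\end{abstract}

\maketitle

\section{Introduction}

Unitary vertex algebras (see [DL], [CKLW]) are the algebraic form of
unitary chiral conformal field theories. Their modes span an infinite
dimensional Lie algebra, and they are also unbounded operators on a Hilbert
space. To do analysis with these operators one wants energy bounds, which
say that they grow at most polynomially with the energy. Such bounds are
classical for the Virasoro algebra and the affine Lie algebras. In those
examples positivity also forces a nonzero central charge to be at least
$1/2$ and a nonzero level to be at least $1$, so that the structure
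constants of normalized generators cannot be large. Neither property has
been known for general unitary vertex algebras.

In this paper we prove both. We show that for each $h\in\N$ there is a
number $C_h$ such that
\[
\|P_EY_M(a,1)P_E\|\le C_h\|a\|E^h\qquad (E\ge 1)
\]
for every unitary M\"obius vertex algebra $V$, every $a\in V$ of weight $h$
and every unitary $V$-module $M$. Here $P_E$ is the projection onto the
vectors of energy at most $E$, and weight spaces are finite dimensional as
usual. We assume neither a conformal vector nor finite generation. The
constant is the same for all $V$ and $M$, and the exponent cannot be
lowered.

Thus all unitary M\"obius vertex algebras and all their unitary modules are
energy-bounded. Moreover, the operator product coefficients of unit vectors
are bounded in terms of their weights alone. It follows that any sequence
of unitary vertex algebras whose weight spaces have bounded dimensions has
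a convergent subsequence, however the central charges behave. It also
follows that only generalized free fields are unitary at arbitrarily small
levels.

Dong, Li and Mason [DLM] regard a
vertex algebra $V$ as a vertex Lie algebra $g(V)$, apply the PBW theorem to
it, and let the vacuum act by an arbitrary level. Our proof uses the
bracket of $g(V)$ and a step that resembles a change of level.
If a field is too large we rescale it, and its central terms tend to zero.
The PBW theorem separates iterated brackets from products, and in the limit
we obtain a positive correlation function of level zero. For the Virasoro
algebra, positivity at level zero is excluded by a determinant computed in
[Go]. In general we exclude it by a divisibility argument. A homogeneous
reflection positive function of $2^k$ variables cannot vanish on the
regular $2^k$-gon, so its degree is divisible by $2^k$. The order of the
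pole per variable therefore rises by at least one whenever the number of
colliding variables is doubled, whereas for a field of weight $h$ it can
never exceed $h$.

Energy bounds were made a basic hypothesis in [CKLW], and for vertex
operator algebras they are part of Conjecture 8.18 there. The corresponding
property of all irreducible unitary modules is a hypothesis in [Gu] (cf.\
[CT]). For M\"obius vertex algebras, the Wightman fields of [RTT] were
constructed without assuming such bounds. Carpi and Tomassini [CT] showed
that energy bounds pass to certain extensions. The strongest results known
to us are in [O] and [HT]. The first treats strongly rational unitary
vertex operator algebras and their modules. The second treats the vertex
operator algebras that come from conformal nets. Both need a conformal
vector as well as their further hypothesis.

Several of our tools are borrowed. The repeated reflections in Lemma
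\ref{lpolygon} are those of the chessboard estimate [FILS]. The bound on an
energy-lowering operator by its commutator goes back to Buchholz [Bu], and
versions of it are used in [CTW] and [O]. The model-independent description
of products of a field underlies Roitman's free vertex algebras [R]. Our
constants come from a compactness argument and are not explicit. We do not
discuss strong locality.

Here is the plan of the paper. Section 2 concerns rational functions and
does not involve vertex algebras. In Section 3 we recall the definitions
and derive two estimates from the bracket of $g(V)$. In Section 4 we prove
the main theorem, first with an unspecified exponent and then with the
exponent $h$. Section 5 contains the applications.

\section{Reflection positive rational functions}

In this section we show that positivity forces a symmetric rational
function to have poles of high order.

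We write $\HH$ for the open upper half-plane. A \emph{tuple} is a finite
sequence of distinct complex numbers. For $t=(t_1,\dots,t_r)$ we put
$x+\eps t=(x+\eps t_1,\dots,x+\eps t_r)$. Inner products are linear in the
second variable.

\begin{definition}
Let $\F_m$ be the space of symmetric rational functions of $m$ variables
which are regular at all tuples. We call $f\in\F_{2n}$ \emph{reflection
positive} if $(t,t')\mapsto f(t,\overline{t'})$ is a positive semidefinite
kernel on the set of $n$-tuples in $\HH$.
\end{definition}

\begin{lemma}\label{lpolygon}
Let $r\ge2$ be a power of $2$. If $0\ne g\in\F_r$ is reflection positive
and homogeneous of degree $d$, then $r$ divides $d$.
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality, $g(t,\overline{t'})\ne0$ implies
$g(t,\bar t)\ne0$ for $t,t'$ in $\HH$. A rotation multiplies $g$ by a
nonzero number, so the same holds for every line through $0$. That is, if
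$g$ is nonzero at a tuple with $r/2$ points on each side of the line, it
stays nonzero when the points on one side are replaced by the mirror images
of the others.

Let $\zeta=e^{2\pi i/r}$. Since $g\ne0$, there are $\rho_j>0$ with
\[
g(\rho_0,\rho_1\zeta,\dots,\rho_{r-1}\zeta^{r-1})\ne0 .
\]
Suppose that $\rho_0=\dots=\rho_{b-1}$, where $1\le b\le r/2$. Reflect in
the line through $e^{\pi i(2b-1)/r}$, keeping the side which contains these
$b$ points. The new tuple has the same form, with
$\rho_0=\dots=\rho_{2b-1}$. Starting from $b=1$ we reach
$g(1,\zeta,\dots,\zeta^{r-1})\ne0$. Multiplication by $\zeta$ permutes
these points, so $\zeta^d=1$.
\end{proof}

Let $0\ne f\in\F_m$ and $1\le r<m$. Consider the Laurent expansion
\begin{equation}\label{ecluster}
f(x+\eps t,y)=\sum_{d\in\Z}\eps^df_{r,d}(t;x,y),
\end{equation}
where $t$ has $r$ entries and $y$ has $m-r$. Each $f_{r,d}$ is rational,
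homogeneous of degree $d$ in $t$, and regular when $t$ and $(x,y)$ are
tuples.

\begin{definition}
We denote by $-D(r)$ the least $d$ with $f_{r,d}\ne0$, and we put
$g_r=f_{r,-D(r)}$. We call $f$ \emph{connected} if every $f_{r,d}$ with
$1\le r<m$ tends to $0$ as $x\to\infty$.
\end{definition}

Thus $D(r)$ is the order of the pole when $r$ variables collide, and
$D(1)=0$.

\begin{lemma}\label{ldouble}
Let $0\ne f\in\F_{2n}$ be reflection positive and connected. Then
$D(2r)>2D(r)$ for $1\le r<n$.
\end{lemma}

\begin{proof}
Put $D=D(r)$ and assume that $D(2r)\le2D$. Choose vectors $\psi(w)$ in a
Hilbert space, indexed by the $n$-tuples in $\HH$, such that
$(\psi(w'),\psi(w))=f(w,\overline{w'})$. Fix an $r$-tuple $t$ and an
$(n-r)$-tuple $u$ in $\HH$. When $(x,x',u,\bar u)$ is a tuple, the function
\[
\Psi(\eps,\eps')=(\eps\eps')^Df(x+\eps t,\,u,\,x'+\eps'\bar t,\,\bar u)
\]
is holomorphic at $(0,0)$, since it has no pole along either axis. Its
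value $K(x,x')$ there is rational in $x$ and $x'$. The poles of $K$ lie
where $x=x'$ or where $x$ or $x'$ is an entry of $(u,\bar u)$.

We claim that $K$ has no pole along $x=x'$. Take $x'=x+\delta$ with
$\delta>0$ small. Then $K(x,x')$ is the mean of $\Psi$ over
$|\eps|=|\eps'|=c\delta$, where $c>0$ is small and depends only on $t$. On
this torus the $2r$ colliding points are $x+\delta s$, with $s$ in a fixed
compact set of tuples. Hence
$K(x,x+\delta)=O(\delta^{2D-D(2r)})=O(1)$, as claimed.

Let $x\in\HH$ differ from the entries of $u$. Since $\Psi$ is continuous at
$(0,0)$, the vectors $\eps^D\psi(x+\eps t,u)$ converge as
$\eps\downarrow0$. Their limit $\xi(x)$ satisfies
\begin{equation}\label{exi}
(\xi(x'),\xi(x))=K(x,\overline{x'}),\qquad
(\psi(w),\xi(x))=g_r(t;x,u,\bar w).
\end{equation}
In particular $\xi$ is holomorphic. Choose $\sigma>0$ with $|u_j|>4\sigma$
for all $j$. By the claim, $K$ is holomorphic for $|x|,|x'|\le4\sigma$. The
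first identity in \eqref{exi} and Cauchy's estimate give
\[
\|\xi^{(k)}(i\sigma)/k!\|^2=O\bigl((3\sigma)^{-2k}\bigr).
\]
So $\xi$ extends holomorphically to the disc $|x-i\sigma|<3\sigma$, which
meets the lower half-plane. By the second identity, $g_r(t;x,u,\bar w)$ has
no pole at $x=\bar w_1$ when $\bar w_1$ lies in this disc.

This holds for a nonempty open set of $(t,u,w)$. As $g_r(t;x,y)$ is
rational and symmetric in $y$, it has no pole along any $x=y_j$. It is
therefore a polynomial in $x$. Connectedness now gives $g_r=0$, a
contradiction.
\end{proof}

\begin{proposition}\label{ppoles}
Let $0\ne f\in\F_{2n}$ be reflection positive and connected. Then
$D(2^k)\ge k2^k$ whenever $2^k<2n$.
\end{proposition}

\begin{proof}
Let $r=2^k$ with $k\ge1$. The points $(x,u,\bar u)$, with $x$ real and $u$
an $(n-r/2)$-tuple in $\HH$, are Zariski dense. Choose one for which
$g(t)=g_r(t;x,u,\bar u)$ is not identically zero. For $(r/2)$-tuples $t,t'$
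in $\HH$ we have
\[
g(t,\overline{t'})=\lim_{\eps\downarrow0}\eps^{D(r)}
f(x+\eps t,\,u,\,x+\eps\overline{t'},\,\bar u),
\]
so $g$ is reflection positive. By Lemma \ref{lpolygon} the numbers
$D(2^k)/2^k$ are integers. They start at $D(1)=0$ and increase strictly by
Lemma \ref{ldouble}.
\end{proof}

\begin{example}
The vacuum correlation functions of a Heisenberg field are reflection
positive up to sign and have $D(2^k)=2^k$ for $k\ge1$. So connectedness
cannot be omitted.
\end{example}

\section{Unitary vertex algebras and their vertex Lie algebras}

In this section we fix the definitions and obtain the estimates that follow
from the bracket of the modes. Locality and associativity of vertex
operators are used in the form given in [FHL].

For a vertex algebra $V$ we write $Y(a,z)=\sum_ja_{(j)}z^{-j-1}$. If $a$
has weight $p$ and $M$ is a module, we also write
$Y_M(a,z)=\sum_ka_kz^{-k-p}$, and we extend $a\mapsto a_k$ linearly.

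\begin{definition}\label{dunitary}
(1) A \emph{M\"obius vertex algebra} is a vertex algebra
$V=\bigoplus_{n\in\N}V_n$, with $V_0=\C\vac$ and $\dim V_n<\infty$,
together with operators $L_{-1},L_0,L_1$. We require $L_0=n$ on $V_n$,
$L_{-1}a=a_{(-2)}\vac$, and, for $m,n\in\{0,\pm1\}$,
\begin{equation}\label{emob}
\begin{gathered}
{}[L_m,L_n]=(m-n)L_{m+n},\\
[L_n,Y(a,z)]=\sum_{j=-1}^n\binom{n+1}{j+1}z^{n-j}Y(L_ja,z).
\end{gathered}
\end{equation}

(2) It is \emph{unitary} if it has an inner product with $\|\vac\|=1$ and
an antiunitary involutive automorphism $\theta$, commuting with the $L_n$,
such that
\begin{equation}\label{eadj}
L_n^*=L_{-n},\qquad a_k^*=(a^\dagger)_{-k},\quad\text{where }
a^\dagger=e^{L_1}(-1)^{L_0}\theta a .
\end{equation}

(3) A \emph{unitary module} is a $V$-module $M=\bigoplus_{s\ge0}M_s$, with
$s$ real, which has an inner product and operators $L_n$ satisfying
\eqref{emob} and \eqref{eadj}, with $L_0=s$ on $M_s$. We require each
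$\bigoplus_{s\le E}M_s$ to be finite dimensional, and we denote the
projection onto it by $P_E$.
\end{definition}

\begin{example}
Every simple unitary vertex operator algebra is a unitary M\"obius vertex
algebra, and its ordinary unitary modules are orthogonal sums of modules as
in (3). A generalized free field of weight greater than $1$ generates an
example without a conformal vector. Every unitary $V$ is a unitary module
over itself.
\end{example}

From now on $V$ and $M$ are unitary. The vertex Lie algebra $g(V)$ of [DLM]
acts on $M$ by the modes, with the bracket
\begin{equation}\label{ebracket}
[a_k,b_l]=\sum_{j\ge0}\binom{k+p-1}{j}(a_{(j)}b)_{k+l}\qquad(a\in V_p).
\end{equation}
The mode $a_k$ lowers the energy by $k$. For an integer $E\ge2$ put
\[
|a|_E=\|P_EY_M(a,1)P_E\|=\Bigl\|\sum_{|k|\le E}P_Ea_kP_E\Bigr\| .
\]
Since $Y_M(L_{-1}a,1)=[L_0,Y_M(a,1)]-pY_M(a,1)$ for $a\in V_p$, we have
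\begin{equation}\label{ederiv}
|L_{-1}a|_E\le(2E+p)|a|_E .
\end{equation}

We call $a\in V_p$ \emph{Hermitian} if $L_1a=0$ and $\theta a=(-1)^pa$. In
that case $a_k^*=a_{-k}$. For $p\ge1$, unitarity gives the orthogonal
decomposition
\begin{equation}\label{edecomp}
V_p=\bigoplus_{j=0}^{p-1}L_{-1}^j(V_{p-j}\cap\ker L_1).
\end{equation}
The operator $L_{-1}L_1$ acts on these summands by the distinct scalars
$j(2p-j-1)$. Each $b\in V_q\cap\ker L_1$ equals $b'+ib''$, where
$b'=(b+b^\dagger)/2$ and $b''=(b-b^\dagger)/2i$ are Hermitian of norm at
most $\|b\|$.

For a trigonometric polynomial $g(\zeta)=\sum\hat g_k\zeta^k$ put
$a(g)=\sum\hat g_ka_k$. Let $\|g\|_1$ be the mean of $|g|$ on the unit
circle. Averaging over conjugation by $e^{i\vartheta L_0}$ gives
\begin{equation}\label{esmear}
\|P_Ea(g)P_E\|\le\|g\|_1|a|_E,\qquad\text{in particular}\quad
\|P_Ea_kP_E\|\le|a|_E .
\end{equation}
If $j\in\N$ is fixed and $\chi$ ranges over a bounded subset of
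$C_c^\infty(\R)$, Poisson summation gives
\begin{equation}\label{epoisson}
\Bigl\|(\zeta-1)^j\sum_k\chi(k/R)\zeta^k\Bigr\|_1\le CR^{-j}\qquad(R\ge1).
\end{equation}

Our first estimate bounds a field by its bracket with itself.

\begin{lemma}\label{lbracket}
Let $a\in V_p$ be Hermitian, with $p\ge1$. There is a constant $C$,
depending only on $p$, such that
\[
|a|_E^2\le CS,\qquad\text{where }S=\sum_{j=1}^{2p-1}E^{j+1}|a_{(j)}a|_E .
\]
\end{lemma}

\begin{proof}
Let $B$ be a finite sum of modes which lower the energy by at least
$\tau>0$, and put $\kappa=\|P_E[B,B^*]P_E\|$. For $s\le E$ we have
\[
\|B^*P_s\|^2\le\kappa+\|BP_s\|^2\le\kappa+\|B^*P_{s-\tau}\|^2 .
\]
Iterating until the energy is negative, we get
\begin{equation}\label{echain}
\|BP_E\|^2,\ \|B^*P_E\|^2\le(1+E/\tau)\kappa .
\end{equation}

Choose a real smooth function $\chi$, supported in $[1/2,2]$, with
$\sum_{i\ge0}\chi(k/2^i)=1$ for $k\ge1$. For $R=2^i\le2E$ put
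$B_R=\sum_k\chi(k/R)a_k$. Antisymmetrizing \eqref{ebracket} removes its
term $j=0$:
\[
[a_k,a_{-l}]=\frac12\sum_{j\ge1}
\left(\binom{k+p-1}{j}-\binom{-l+p-1}{j}\right)(a_{(j)}a)_{k-l}.
\]
In $[B_R,B_R^*]$ there are at most $2R$ values of $k$. For each of them we
estimate the sum over $l$ by \eqref{esmear} and \eqref{epoisson}. This
gives
\[
\|P_E[B_R,B_R^*]P_E\|\le C\sum_{j\ge1}R^{j+1}|a_{(j)}a|_E\le C(R/E)^2S .
\]
By \eqref{echain} with $\tau=R/2$, the norms of $B_RP_E$ and $B_R^*P_E$ are
at most $C\sqrt{RS/E}$. Summing over $R$, we see that the nonzero modes
contribute at most $C\sqrt S$ to $|a|_E$. Since $B_1=a_1$, we also have
\[
b:=\max(\|a_1P_E\|,\|a_{-1}P_E\|)\le C\sqrt{S/E}.
\]

It remains to bound the self-adjoint operator $a_0$. Let $n(s)$ be its norm
on $M_s$, where $s\le E$. Take a unit eigenvector $v\in M_s$ whose
eigenvalue $\lambda$ has modulus $n(s)$. We use the relations
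\[
[L_1,a_{-1}]=pa_0,\qquad[L_1,a_0]=(p-1)a_1,\qquad
\|L_{-1}v\|^2=\|L_1v\|^2+2s .
\]
If $\|L_1v\|^2\le E$, then $p\lambda=(L_{-1}v,a_{-1}v)-(a_1v,L_1v)$ gives
$n(s)\le3b\sqrt E$. Otherwise $s\ge1$, and
$a_0L_1v=\lambda L_1v-(p-1)a_1v$ gives $n(s)\le n(s-1)+pb/\sqrt E$. After
at most $E$ steps we obtain $n(s)\le(3+p)b\sqrt E\le C\sqrt S$.
\end{proof}

Now fix $h\ge1$. A \emph{model} is a triple $(V,M,\phi)$ with
$\phi\in V_h$ Hermitian. The letter $C$ denotes constants that depend
neither on the model nor on $E$. Put
\[
\Delta_m(z)=\prod_{1\le i<j\le m}(z_i-z_j)^{2h},\qquad
d_m=\deg\Delta_m=hm(m-1).
\]
As $\phi_{(j)}\phi=0$ for $j\ge2h$, the series
\[
\Phi_m(z)=\Delta_m(z)Y(\phi,z_1)\cdots Y(\phi,z_m)\vac
=\sum_{\alpha\in\N^m}w_\alpha z^\alpha
\]
is symmetric and has no negative powers. The vector $w_\alpha$ has weight
\[
p(\alpha)=|\alpha|+mh-d_m .
\]
It is zero if $p(\alpha)<0$, and a multiple of $\vac$ if $p(\alpha)=0$.

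\begin{definition}
A \emph{word of type $(m,p)$} is a linear combination of the $w_\alpha$
with $\alpha\in\N^m$ and $p(\alpha)=p$, whose coefficients do not depend on
the model. We put
\[
\beta_{m,p}=\max\{|w_\alpha|_E\mid\alpha\in\N^m,\ p(\alpha)=p\},
\]
the maximum of the empty set being $0$.
\end{definition}

Thus $\beta_{1,h}=|\phi|_E$, and $|a|_E\le C\beta_{m,p}$ for each word $a$
of type $(m,p)$. Associativity gives
\begin{equation}\label{eassoc}
Y(\Phi_m(z),x)\Phi_{m'}(y)
=\prod_{i,j}(x+z_i-y_j)^{-2h}\,\Phi_{m+m'}(x+z,y),
\end{equation}
expanded in nonnegative powers of the $z_i$ and $y_j$. So if $a$ and $b$
are words of types $(m,p)$ and $(m',p')$, then $a_{(j)}b$ is a word of type
$(m+m',p+p'-j-1)$. We also have $\theta w_\alpha=(-1)^{mh}w_\alpha$ and
\[
L_{-1}\Phi_m=\sum_i\partial_i\Phi_m,\qquad
L_1\Phi_m=\sum_i\bigl(z_i^2\partial_i+2h(2-m)z_i\bigr)\Phi_m .
\]
Hence $\theta$ and $L_{\pm1}$ send words to words with the same $m$.

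\begin{corollary}\label{cbracket}
For fixed $m,p\ge1$ we have
$\beta_{m,p}^2\le C\sum_{q=0}^{2p-1}E^{2p-q}\beta_{2m,q}$.
\end{corollary}

\begin{proof}
The projections in \eqref{edecomp} are fixed polynomials in $L_{-1}L_1$. So
each $w_\alpha$ of weight $p$ is a fixed combination of vectors
$L_{-1}^ja$, where $a$ is a Hermitian word of type $(m,p-j)$ and $j<p$.
Apply \eqref{ederiv} and Lemma \ref{lbracket}.
\end{proof}

Our second estimate is a quantitative form of PBW ordering in $g(V)$.

\begin{lemma}\label{lpbw}
Fix words $a^1,\dots,a^r$ of types $(m_i,p_i)$. If $K\ge2$ and
$|k_i|\le K$ for all $i$, then
\[
\|P_Ea^1_{k_1}\cdots a^r_{k_r}P_E\|\le K^C\max\prod_I\beta_{m_I,q_I}.
\]
The maximum runs over the partitions of $\{1,\dots,r\}$ into blocks $I$,
with $m_I=\sum_{i\in I}m_i$, and over the integers
$q_I\le\sum_{i\in I}p_i-(|I|-1)$.
\end{lemma}

\begin{proof}
Suppose that $k_1\le\dots\le k_r$. As the factors act, the energy first
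falls and then rises. We may therefore insert $P_E$ between them and use
\eqref{esmear}. In general we reorder the factors by \eqref{ebracket}. Each
correction term replaces two words $a,b$ by a word $a_{(j)}b$ with $j\ge0$,
and has a coefficient polynomial in the $k_i$. Induction on $r$ completes
the proof.
\end{proof}

Finally we record the properties of the correlation functions
\[
G_m(z)=\Delta_m(z)P_EY_M(\phi,z_1)\cdots Y_M(\phi,z_m)P_E .
\]

\begin{lemma}\label{lcorr}
(1) $G_m$ is a symmetric Laurent polynomial whose exponents have modulus at
most $CE$. Its Taylor series at $(1,\dots,1)$ is
\[
G_m(1+y)=\sum_{\alpha\in\N^m}P_EY_M(w_\alpha,1)P_E\,y^\alpha .
\]

(2) Fix $v\in P_EM$ and put $F_m(z)=(v,G_m(z)v)/\Delta_m(z)$. For tuples
$z,z'$ in the punctured unit disc, of any lengths $r,r'$, the kernel
\[
\prod_j\overline{z_j'}^{\,-2h}\;F_{r+r'}(z,1/\overline{z'})
\]
is positive semidefinite.
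\end{lemma}

\begin{proof}
By locality any variable can be moved next to either copy of $P_E$, and
this bounds its exponent on both sides. The Taylor series is given by
associativity on $M$. For (2), assume first that the moduli decrease
strictly along each tuple. Let $\psi_s(z)$ be the component of
$Y_M(\phi,z_1)\cdots Y_M(\phi,z_r)v$ in $M_s$. Since
$\phi_k^*=\phi_{-k}$, the kernel equals the convergent sum
$\sum_s(\psi_s(z'),\psi_s(z))$. The general case follows by symmetry and
continuity.
\end{proof}

\begin{remark}\label{rlimit}
By (1), if $\eta>0$ and all $|\eta s_i|<1$, then
\begin{equation}\label{escale}
\eta^{mh}F_m(1+\eta s)=\Delta_m(s)^{-1}
\sum_\alpha\eta^{p(\alpha)}(v,Y_M(w_\alpha,1)v)\,s^\alpha .
\end{equation}
Put $s=it$ and let $\eta\to0$. The unit disc becomes $\HH$, and
$z\mapsto1/\bar z$ becomes $t\mapsto\bar t$. So if $m$ is even and positive
multiples of \eqref{escale} converge locally uniformly to $f(s)$, then
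$f(it)$ has the reflection positivity property on the domain of
convergence.
\end{remark}

\section{Bounding a vertex operator by its central terms}

The goal of this section is to prove the main theorem. We keep $h\ge1$
fixed and put
\[
N=2^{h+2},\qquad
\gamma=\max\{\|w_\alpha\|^{1/m}\mid m\le N,\ \alpha\in\N^m,\ p(\alpha)=0\}.
\]
The number $\gamma$ measures the central terms in products of at most $N$
copies of $\phi$. It does not depend on $M$, and $\beta_{m,0}\le\gamma^m$
for $m\le N$. Multiplying $\phi$ by $c>0$ multiplies $\gamma$ by $c$ and
$\beta_{m,p}$ by $c^m$.

\begin{proposition}\label{prough}
There is a number $A>0$, depending only on $h$, such that
$|\phi|_E\le E^A\gamma$ for every model and every integer $E\ge2$.
\end{proposition}

\begin{proof}
Suppose not. For each $\nu\ge1$ choose a model and an $E$ with
$|\phi|_E>E^{\nu(h+1)}\gamma$. All quantities below depend on $\nu$. Put
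\[
\eta=E^{-\nu},\qquad
\rho_m=\max_{0\le p\le mh}\eta^p\beta_{m,p}\quad(1\le m\le N).
\]
Rescale $\phi$ so that $\max_m\rho_m=1$. Then $\eta^h|\phi|_E\le1$, so
$\gamma<\eta$.

Call a quantity $X$ \emph{moderate} if $|X|\le E^C$ for some $C$, and
\emph{negligible} if $E^CX\to0$ as $\nu\to\infty$ for every $C$. Since
$E\ge2$, constants are moderate, while $\eta$ and $\gamma$ are negligible.

\emph{Step 1. High weights are negligible.} Let $m\le N$. Each coefficient
of $G_m$ is a combination, with bounded coefficients, of boundedly many
operators $P_E\phi_{k_1}\cdots\phi_{k_m}P_E$ with $|k_i|\le CE$. By Lemma
\ref{lpbw} its norm is at most $E^C\eta^{-mh}$. A bound of the same form
then holds for $G_m(1+y)$ on the polydisc $|y_i|\le1/E$. Cauchy's estimate
gives
\begin{equation}\label{etail}
\eta^p\beta_{m,p}\le E^C(E\eta)^{p-mh},
\end{equation}
with $C$ independent of $p$. So $\eta^p\beta_{m,p}$ is negligible for
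$p>mh$. Moreover, for unit vectors $v$, the sum of the terms with
$p(\alpha)>mh$ in \eqref{escale} is negligible, locally uniformly in the
tuple $s$.

\emph{Step 2. The limit function.} Let $m\le N/2$. For $1\le p\le mh$,
Corollary \ref{cbracket} gives
\[
(\eta^p\beta_{m,p})^2\le C\sum_{q<2p}(E\eta)^{2p-q}\eta^q\beta_{2m,q}
\le CE\eta .
\]
Also $\beta_{m,0}\le\gamma^m$. Thus $\rho_m$ is negligible for $m\le N/2$.

Pass to a subsequence on which each $-\log\rho_m/\log E$ converges in
$[0,\infty]$. Then either $\rho_m$ is negligible or $1/\rho_m$ is moderate.
From now on $m$ denotes the least index with $1/\rho_m$ moderate. It exists
by our normalization, and $N/2<m\le N$. Together with Step 1 this shows
that
\begin{equation}\label{eshort}
\eta^q\beta_{r,q}\ \text{ is negligible for all $r<m$ and all $q$.}
\end{equation}

The norm of an operator is at most twice its numerical radius. So we can
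choose a unit vector $v\in P_EM$ such that
$\eta^{p(\alpha)}|(v,Y_M(w_\alpha,1)v)|\ge\rho_m/2$ for some
$\alpha\in\N^m$ with $p(\alpha)\le mh$. Define a linear functional
$\Lambda$ on $V$ by
\[
\Lambda(a)=\rho_m^{-1}\eta^p(v,Y_M(a,1)v)\qquad(a\in V_p,\ p\le mh),
\]
and by $\Lambda=0$ in higher weights. The polynomials $\Lambda(\Phi_m(s))$
have bounded degree, and their largest coefficient has modulus in
$[1/2,1]$. On a subsequence they converge to a nonzero polynomial $Q$. By
Step 1,
\begin{equation}\label{elimit}
\rho_m^{-1}\eta^{mh}F_m(1+\eta s)\longrightarrow f(s):=Q(s)/\Delta_m(s)
\end{equation}
locally uniformly on tuples, and $0\ne f\in\F_m$.

\emph{Step 3. The index $m$ is even.} Suppose that $m=2n+1$, so that
$m+1\le N$. By \eqref{escale} and Step 1, the function
$\eta^{(m-1)h}F_{m-1}(1+\eta s)$ is negligible and
$\eta^{(m+1)h}F_{m+1}(1+\eta s)$ is bounded, both locally uniformly. Apply
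the Cauchy--Schwarz inequality to the kernel of Lemma \ref{lcorr} (2), with
tuples of lengths $n$ and $n+1$. We find that $\eta^{mh}F_m(1+\eta s)$ is
negligible when $n$ entries of $s$ have negative real part and the others
have positive real part. By \eqref{elimit}, $f$ vanishes on an open set,
which is impossible.

So $m$ is even, and $f(it)$ is reflection positive by Remark \ref{rlimit}.

\emph{Step 4. The function $f$ is connected, and $D(r)\le rh$.} Let
$1\le r<m$. By \eqref{eassoc}, the expansion of
$\Delta_r(t)\Delta_{m-r}(y)f(x+t,y)$ in nonnegative powers of $t$ and $y$
is
\[
\sum_{\alpha\in\N^r}\ \sum_{\alpha'\in\N^{m-r}}\ \sum_{j\in\Z}
\Bigl(\lim_\nu\Lambda\bigl((w_\alpha)_{(j)}w_{\alpha'}\bigr)\Bigr)
t^\alpha y^{\alpha'}x^{-j-1}.
\]
The function $t^\alpha/\Delta_r(t)$ has degree $p(\alpha)-rh$, and
$w_\alpha=0$ when $p(\alpha)<0$. Hence $D(r)\le rh$.

For connectedness we must show that the limits with $j<0$ vanish. For such
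$j$ we have $(w_\alpha)_{(j)}w_{\alpha'}=a_{(-1)}b$, where $b=w_{\alpha'}$
and $a$ is a multiple of $L_{-1}^{-j-1}w_\alpha$. These are words, say of
types $(r,p_1)$ and $(m-r,p_2)$ for $a$ and $b$ respectively. We may assume
that $p=p_1+p_2\le mh$. The formula
\[
(a_{(-1)}b)_d=\sum_{k\le-p_1}a_kb_{d-k}+\sum_{k>-p_1}b_{d-k}a_k
\]
writes $P_EY_M(a_{(-1)}b,1)P_E$ as a sum of at most $CE^2$ products of two
modes, with indices of modulus at most $CE$. By Lemma \ref{lpbw},
\[
\eta^p|a_{(-1)}b|_E\le E^C\max_{q_i\le p_i}
(\eta^{q_1}\beta_{r,q_1})(\eta^{q_2}\beta_{m-r,q_2})
+E^C\eta\max_{q<p}\eta^q\beta_{m,q}.
\]
The first term is negligible by \eqref{eshort}, and the second is at most
$E^C\eta$. Since $1/\rho_m$ is moderate, $\Lambda(a_{(-1)}b)\to0$.

These two properties are unchanged by the substitution $s=it$. As
$m>2^{h+1}$, Proposition \ref{ppoles} now gives
\[
(h+1)2^{h+1}\le D(2^{h+1})\le h\,2^{h+1},
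\]
a contradiction.
\end{proof}

A second use of Lemma \ref{lpolygon} yields the correct exponent.

\begin{proposition}\label{psharp}
There is a constant $C$, depending only on $h$, such that
$|\phi|_E\le C\gamma E^h$ for every model and every integer $E\ge2$.
\end{proposition}

\begin{proof}
Suppose that for each $\nu\ge1$ there are a model and an $E_0\ge2$ with
$|\phi|_{E_0}>\nu\gamma E_0^h$. By Proposition \ref{prough}, the sequence
$E^{-A-h}|\phi|_E$ tends to $0$. Let $E\ge E_0$ be an integer at which it
is largest, and rescale $\phi$ so that $|\phi|_E=E^h$. Then
\begin{equation}\label{edoubling}
\gamma<1/\nu,\qquad
|\phi|_{\lambda E}\le\lambda^{A+h}E^h\quad(\lambda=1,2,\dots).
\end{equation}
Also $E\to\infty$ as $\nu\to\infty$, because $1\le E^A\gamma$.

Let $m\le N$. We claim that
\begin{equation}\label{elocal}
\|G_m(z)\|\le CE^{mh-d_m}\qquad\text{if all }|z_i-1|\le1/E .
\end{equation}
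Choose $\chi\in C_c^\infty(\R)$, independent of $\nu$, such that
$\chi(n/E)=1$ for every exponent $n$ in $G_m$. Put
$k_i(\zeta)=\sum_n\chi(n/E)z_i^n\zeta^{-n}$. Then $G_m(z)$ is the constant
term of $G_m(\zeta_1,\dots,\zeta_m)\prod_ik_i(\zeta_i)$. Expand
$\Delta_m(\zeta)$ as a homogeneous polynomial in the $\zeta_i-1$. This
writes $G_m(z)$ as a fixed combination of operators
\[
P_E\phi(g_1)\cdots\phi(g_m)P_E,\qquad
g_i=\zeta^{-h}(\zeta-1)^{j_i}k_i(\zeta),\qquad\sum_ij_i=d_m .
\]
The functions $x\mapsto\chi(x)z_i^{Ex}$ form a bounded subset of
$C_c^\infty(\R)$, so $\|g_i\|_1\le CE^{-j_i}$ by \eqref{epoisson}. Each
$\phi(g_i)$ changes the energy by at most $CE$. Now \eqref{esmear} and
\eqref{edoubling} give \eqref{elocal}.

By Cauchy's estimate, $|w_\alpha|_E\le CE^{p(\alpha)}$, with $C$
independent of $\alpha\in\N^m$. Pass to a subsequence on which all the
limits $b_{m,p}=\lim E^{-p}\beta_{m,p}$ exist. Let $p_m$ be the least $p$
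with $b_{m,p}>0$, if there is one. Then $p_1=h$, and $p_m\ge1$ because
$\gamma\to0$. If $p_m$ exists and $2m\le N$, Corollary \ref{cbracket} shows
that $p_{2m}$ exists and
\begin{equation}\label{edescent}
p_{2m}<2p_m .
\end{equation}

Let $m$ be a power of $2$ with $2\le m\le N$. Choose unit vectors
$v\in P_EM$ such that $|(v,Y_M(w_\alpha,1)v)|\ge\beta_{m,p_m}/2$ for some
$\alpha\in\N^m$ with $p(\alpha)=p_m$. With $\eta=1/E$, the power series in
\eqref{escale} have uniformly bounded coefficients. On a subsequence they
converge locally uniformly in the unit polydisc. Let $f$ be the resulting
limit of \eqref{escale}. Its lowest homogeneous part
\[
g(s)=\lim_{\eps\downarrow0}\eps^{mh-p_m}f(\eps s)
\]
is a nonzero element of $\F_m$ of degree $p_m-mh$. By Remark \ref{rlimit},
$g(it)$ is reflection positive. So $m$ divides $p_m$ by Lemma
\ref{lpolygon}.

By \eqref{edescent}, the numbers $p_{2^k}/2^k$ for $0\le k\le h$ are
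therefore strictly decreasing positive integers. There are $h+1$ of them
and the first is $h$, which is impossible.
\end{proof}

We can now prove our main result.

\begin{theorem}\label{tmain}
For every $h\in\N$ there is a number $C_h$ such that
\[
\|P_EY_M(a,1)P_E\|\le C_h\|a\|E^h
\]
for every unitary M\"obius vertex algebra $V$, every unitary $V$-module
$M$, every $a\in V_h$ and every real $E\ge1$.
\end{theorem}

\begin{proof}
The case $h=0$ is trivial. The left side increases with $E$, so we may take
$E$ to be an integer $\ge2$.

Let $h\ge1$ and let $\phi\in V_h$ be Hermitian. Choose $m\le N$ and
$\alpha\in\N^m$ with $p(\alpha)=0$ and $\|w_\alpha\|=\gamma^m$. By its
definition, $w_\alpha$ is a fixed combination of vectors
$\phi_{k_1}\cdots\phi_{k_m}\vac$ with $|k_i|\le C$. The vector
$\phi_{k_m}\vac$ is zero or equal to $L_{-1}^j\phi/j!$ with $j\le C$, so
its norm is at most $C\|\phi\|$. Apply Proposition \ref{psharp}, for the
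model $(V,V,\phi)$, to the other $m-1$ factors. We get
$\gamma^m\le C\gamma^{m-1}\|\phi\|$,and so $\gamma\le C\|\phi\|$. Proposition \ref{psharp}, now for
$(V,M,\phi)$, proves the theorem for $\phi$.

A general $a\in V_h$ equals $\sum_{j<h}L_{-1}^ja^j$ as in \eqref{edecomp},
where $\|a^j\|\le\|L_{-1}^ja^j\|\le\|a\|$. Split each $a^j$ into its two
Hermitian parts and use \eqref{ederiv}.
\end{proof}

\begin{remark}
If $a\in V_h$, $L_1a=0$ and $E\ge h$ is an integer, then
\[
\|P_EY(a,1)\vac\|^2=\binom{E+h}{2h}\|a\|^2 .
\]
So the exponent $h$ cannot be lowered. A single mode can grow more slowly
than $Y(a,1)$. For $h\ge2$, the order $h-1$ is proved in [O] in the
strongly rational case. We do not obtain that refinement.
\end{remark}

\section{Structure constants and levels of unitary vertex algebras}

In this section we draw three consequences from Theorem \ref{tmain}. The
first is energy-boundedness in the sense of [CKLW].

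\begin{corollary}
Let $V$ be a unitary M\"obius vertex algebra and $M$ an orthogonal sum of
unitary $V$-modules. Then
\[
\|a_kv\|\le C_h\|a\|\,\|(L_0+|k|+1)^hv\|
\qquad(a\in V_h,\ k\in\Z,\ v\in M).
\]
In particular, every ordinary unitary module of a simple unitary vertex
operator algebra is energy-bounded.
\end{corollary}

\begin{proof}
For $v\in M_s$ use Theorem \ref{tmain} with $E=s+|k|+1$. The images under
$a_k$ of different weight spaces are orthogonal, as are those of different
summands.
\end{proof}

The next two results use the fact that $C_h$ does not depend on $V$. Limits
of sequences of vertex algebras are studied in [GK].

\begin{corollary}\label{cstructure}
(1) Let $V$ be a unitary M\"obius vertex algebra. If $a\in V_p$, $b\in V_q$
and $r=p+q-j-1$, then
\[
\|a_{(j)}b\|\le C_p\max(1,q,r)^p\,\|a\|\,\|b\| .
\]

(2) Let $V^1,V^2,\dots$ be unitary M\"obius vertex algebras such that
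$\sup_\nu\dim V^\nu_n<\infty$ for each $n$. Then, on a subsequence, the
structure constants in suitable orthonormal bases converge to those of a
unitary M\"obius vertex algebra.
\end{corollary}

\begin{proof}
Part (1) is Theorem \ref{tmain} with $M=V$. For (2), a diagonal argument
lets us assume that each $\dim V_n^\nu$ is eventually constant. Choose
homogeneous orthonormal bases containing $\vac$. The matrix entries of the
products are bounded by (1). Those of $\theta$ and $L_{\pm1}$ are bounded
by unitarity and \eqref{edecomp}. So all of them converge on a further
subsequence. Each axiom, evaluated on given basis vectors, is a polynomial
relation among finitely many entries, and hence holds in the limit.
\end{proof}

We return to the change of level in [DLM]. Let $U$ be a graded subspace of
a unitary M\"obius vertex algebra. Assume that $U$ contains $\vac$ and is
stable under $L_{\pm1}$, $\theta$ and the products $a_{(j)}b$ with $j\ge0$.
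Then $U$ is the base space of a vertex Lie algebra, and $\vac$ gives a
central element which may be represented by any scalar.

\begin{definition}
A number $\ell>0$ is a \emph{unitary level} of $U$ if there are a unitary
M\"obius vertex algebra $W$ and a linear map $\pi:U\to W$ which preserves
$L_0$, $L_{\pm1}$, $\theta$ and the products $a_{(j)}b$ with $j\ge0$, and
which satisfies $\pi(\vac)=\ell\vac$.
\end{definition}

Tensor powers show that every positive integer is a unitary level. The
existence of arbitrarily small unitary levels is a form of infinite
divisibility (cf.\ [H]).

\begin{corollary}
Let $a,b\in U$ be unit vectors of weights $p,q\ge1$, and let
$0\le j\le p+q-2$. Then every unitary level $\ell$ of $U$ satisfies
\[
\ell\ge\frac{\|a_{(j)}b\|^2}{C_p^2(p+q)^{2p}} .
\]
Consequently, $U$ has arbitrarily small unitary levels if and only if it
consists of generalized free fields, that is, $a_{(j)}b\in\C\vac$ for all
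$a,b\in U$ and $j\ge0$.
\end{corollary}

\begin{proof}
For $c\in U$ of weight $r\ge1$ we have
$\|c\|^2=(\vac,[(c^\dagger)_r,c_{-r}]\vac)$. When the bracket is expanded
by \eqref{ebracket}, only the multiples of $\vac$ contribute. The same
formula holds in $W$, so $\|\pi(c)\|^2=\ell\|c\|^2$. Since $a_{(j)}b$ has
positive weight, Corollary \ref{cstructure} (1) applied to $W$ gives
\[
\sqrt\ell\,\|a_{(j)}b\|\le C_p(p+q)^p\ell .
\]
This proves the inequality and the ``only if'' part. Conversely, suppose
that $U$ consists of generalized free fields and let $\ell>0$. Take for $W$
the algebra containing $U$, and let $\pi$ multiply $\vac$ by $\ell$ and the
vectors of positive weight by $\sqrt\ell$. This shows that $\ell$ is a
unitary level.
\end{proof}

\end{document}
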